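\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\pmR}{\partial\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\title{The boundary local time of super-Brownian motion:\\ Minkowski content, Hausdorff measure and the zero set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
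\maketitle

\begin{abstract}
Let $L^x$ be the total local time and $\mR$ the range of super-Brownian motion in dimension $d=2$ or $3$. Hong constructed a boundary local time measure $\cL$ on $\pmR$ as a limit in probability. We prove that the limit holds almost surely, and that $\cL$ is a deterministic multiple of the Minkowski content of $\pmR$. This and a companion limit for the level sets of $L$ settle Hong's three conjectures. We also show that $\cL$ is a deterministic multiple of the Hausdorff measure on $\pmR$ with gauge $r^{d_f}(\log\log(1/r))^{1-d_f/d}$, where $d_f=\dim\pmR$. Finally, we answer a question of Mytnik and Perkins: away from the initial support, $L$ has no zero in the interior of $\mR$, and so $\partial\{L>0\}$ and $\pmR$ coincide there.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}
Throughout, $d=2$ or $3$. Let $M_F$ be the space of finite measures on $\R^d$, and write $S(\mu)$ for the closed support of $\mu$. Under $\P_{X_0}$, let $X$ be a super-Brownian motion with branching rate one started from $X_0\in M_F$. Its canonical measures are denoted by $\N_y$, and $\N_{X_0}=\int\N_y\,X_0(dy)$; see \cite{Per02,Leg99}. The total occupation measure $I=\int_0^\infty X_t\,dt$ is finite. It has a lower semicontinuous density $L^x$, the \emph{local time}, which is continuous on
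\[O:=S(X_0)^c\]
by \cite{Sug89}. Set
\[\mR=S(I)=\overline{\{x:L^x>0\}},\qquad F=\partial\{x:L^x>0\}.\]
We shall use the exponents
\[
p=\begin{cases}2\sqrt2,&d=2,\\ (1+\sqrt{17})/2,&d=3,\end{cases}
\qquad \beta=p-2,\qquad \alpha=\frac{\beta}{4-d},\qquad d_f=d-\beta .
\]
Note that $1/2<\beta<6/7$.

Mytnik and Perkins \cite{MP} proved that $\dim F=d_f$, and Hong, Mytnik and Perkins \cite{HMP} proved the same for $\pmR$. One always has $\pmR\subset F$. The question of equality was raised in \cite{MP} and is listed as open in \cite{Hong}. Equality holds in dimension one \cite{MP}; see \cite{HYZ} for one-dimensional stable branching. Hong constructed a natural measure on the boundary from the approximations
\[\cL^\lambda(dx)=\lambda^{1+\alpha}L^xe^{-\lambda L^x}1(x\in O)\,dx .\]

\begin{theorem}[{\cite[Theorems 1.3, 1.4 and 1.6]{Hong}}]\label{t:hong}
Under $\P_{X_0}$ and $\N_{X_0}$ there is a random measure $\cL$ on $O$, with support $\pmR\cap O$, such that $\cL^\lambda\to\cL$ in probability (in measure, under $\N_{X_0}$) as $\lambda\to\infty$, on sets at positive distance from $S(X_0)$. If $X_0=\delta_0$, then $\cL$ is finite and the convergence takes place in $M_F$.
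\end{theorem}

Hong also made three conjectures \cite[Section 1.2]{Hong}. The first two assert that the rescaled Lebesgue measures of $\{0<L<1/\lambda\}$ and of the $1/\lambda$-neighbourhood of $\pmR$ converge in probability to multiples of $\cL$. The third asserts that $\pmR$ almost surely has a Minkowski content, proportional to $\cL(1)$. We prove all three, with almost sure convergence in each. We also identify $\cL$ with a Hausdorff measure and prove that $F=\pmR$.

\medskip\noindent\textbf{Notation.} $B(x,r)$ is the open ball, $B_r=B(0,r)$, $|E|$ is Lebesgue measure, and $e_1$ is the first basis vector. The rescaled local time at $x$ is
\[L^{x,r}(z)=r^{d-4}L^{x+rz}.\]

\noindent\textbf{Convention on constants.} The positive constants $c,C$ may change from line to line. Estimates under $\P_{X_0}$ are stated for points in a fixed compact set $\cK\subset O$ and for all sufficiently small radii; their constants may depend on $\cK$ and $X_0$. Estimates under $\N_y$, or under $\P_\mu$ for an auxiliary measure $\mu$, have constants independent of $y$ and $\mu$. Numbered statements of \cite{Hong} refer to its January 2020 arXiv version.

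\subsection{Main results}

\begin{theorem}\label{t:as}
Let $c_1=1/(\alpha\Gamma(1+\alpha))$. There is a constant $c_2=c_2(d)\in(0,\infty)$ such that, $\P_{X_0}$-a.s. and $\N_{X_0}$-a.e., the following limits hold vaguely on $O$:
\begin{align*}
\text{(a)}&\quad \cL^\lambda\to\cL &&\text{as }\lambda\to\infty,\\
\text{(b)}&\quad \lambda^\alpha1(0<L^x<1/\lambda)\,dx\to c_1\cL &&\text{as }\lambda\to\infty,\\
\text{(c)}&\quad \eps^{-\beta}1(d(x,\pmR)\le\eps)\,dx\to c_2\cL &&\text{as }\eps\downarrow0.
\end{align*}
Under $\P_{\delta_0}$ and $\N_0$ they hold weakly in $M_F$. In particular, the $d_f$-dimensional Minkowski content of $\pmR$ then exists and equals $c_2\cL(1)\in(0,\infty)$.
\end{theorem}

\begin{theorem}\label{t:zero}
$\P_{X_0}$-a.s. and $\N_{X_0}$-a.e.,
\[\{x\in O:L^x>0\}=O\cap\operatorname{Int}(\mR),\qquad\text{and hence}\qquad F\cap O=\pmR\cap O.\]
Under $\P_{\delta_0}$ and $\N_0$ we have $F=\pmR$.
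\end{theorem}

The restriction to $O$ cannot be dropped for general $X_0$; see \cite[Proposition 1.6 and Remark 1.8(b)]{MP}.

Let $\cH^\phi$ be the Hausdorff measure whose gauge, for small $r$, is
\[\phi(r)=r^{d_f}\big(\log\log(1/r)\big)^{\theta},\qquad \theta=\beta/d .\]

\begin{theorem}\label{t:haus}
There is a constant $c_3=c_3(d)\in(0,\infty)$ such that, $\P_{X_0}$-a.s. and $\N_{X_0}$-a.e.,
\[\cH^\phi(E\cap\pmR)=c_3\cL(E)\quad\text{for all Borel sets }E\subset O.\]
In particular $0<\cH^\phi(\pmR)<\infty$, $\P_{\delta_0}$-a.s. and $\N_0$-a.e.
\end{theorem}

Theorems \ref{t:as} and \ref{t:haus} rest on the fact that all local ways of measuring the boundary lead to the same measure. Call a bounded Borel function $\Phi$ on $C(\bar B_1,[0,\infty))$ \emph{admissible} if it is invariant under orthogonal transformations of $\bar B_1$, and if $\Phi(f)=0$ whenever $f\equiv0$ or $\min f>1$. Let $K>0$ be the constant in Hong's formula \cite[Theorem 1.8]{Hong}
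\begin{equation}\label{e:mean}
\N_0(\cL(dx))=K|x|^{-p}\,dx .
\end{equation}

\begin{theorem}\label{t:univ}
If $\Phi$ is admissible, then $c(\Phi)=\lim_{R\to\infty}R^p\,\N_{Re_1}(\Phi(L^{0,1}))$ exists. For every continuous $\varphi$ supported in $\cK$ and all small $\eps$,
\[
\Big\|\eps^{-\beta}\int\varphi(x)\Phi(L^{x,\eps})\,dx-\frac{c(\Phi)}{K}\cL(\varphi)\Big\|_{L^2(\P_{X_0})}\le C\|\Phi\|_\infty\|\varphi\|_\infty\,\eps^{\beta/4}.
\]
\end{theorem}

We do not claim that this rate is optimal, and we have no closed form for $c_2$ or $c_3$.

We comment briefly on the proofs and their sources. Theorem \ref{t:as} follows the scheme of Lawler and Rezaei \cite{LR} (see also \cite{HLLS}), which derives Minkowski content from one- and two-point estimates with polynomial errors. We obtain such errors by stopping the particles on spheres of intermediate radius. The inputs are the one-point asymptotics of \cite{Hong} and the two-point upper bound of \cite{MP}.

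Theorem \ref{t:zero} uses a local modification and a counting argument, in the spirit of \cite{BK}. Near a zero of $L$ there are infinitely many scales at which a hole can be opened at bounded cost. If the zero were interior to $\mR$, each of these modifications would produce the only holes in its vicinity, and the total probability would be too large.

For Theorem \ref{t:haus} we combine the density theorems of \cite{RT} with a spine decomposition, as was done for other exact Hausdorff measures of super-Brownian motion in \cite{DIP,LP95}. The gauge is analogous to the one, $r^\delta(\log\log(1/r))^{1-\delta/2}$, announced in \cite{OAI} for SLE curves of dimension $\delta$. No result of that preprint is used here.

\medskip\noindent\textbf{Organization of the paper.} Section \ref{s:pre} collects facts about exit measures. Section \ref{s:mom} estimates first and second moments of admissible functionals. Theorem \ref{t:zero} is proved in Section \ref{s:zero}, and Theorems \ref{t:as} and \ref{t:univ} in Section \ref{s:as}. Section \ref{s:high} bounds the higher moments of $\cL$, and Section \ref{s:haus} proves Theorem \ref{t:haus}.

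\section{Exit measures and preliminary estimates}\label{s:pre}

\subsection{Known results}
We use the Brownian snake construction \cite{Leg99}. Under $\P_{X_0}$, the measure $I$ is the sum of the occupation measures of the atoms, called \emph{clusters}, of a Poisson process with intensity $\N_{X_0}$. We freely use Mecke's formula and the Harris inequality for Poisson processes \cite[Theorems 4.1, 4.4 and 20.4]{LP}. The measure $\N_y$ is infinite, $\mR$ is compact $\N_y$-a.e., and by \cite{Isc88}
\begin{equation}\label{e:exit}
\N_y(\mR\not\subset B(y,r))=Cr^{-2}.
\end{equation}
These measures are covariant under isometries. They scale as follows: the law of $L^{x,r}$ under $\N_{x+ry}$ is $r^{-2}$ times the law of $L$ under $\N_y$.

Let $U$ be open with compact closure in $O$. With positive $\P_{X_0}$-probability exactly one cluster charges $U$, unless no cluster can. So the law of $L|_U$ under $\N_{X_0}(\,\cdot\,;L|_U\not\equiv0)$ is absolutely continuous with respect to its law under $\P_{X_0}$. It is therefore enough to prove the local assertions of our theorems under $\P_{X_0}$. Under $\P_{\delta_0}$ and $\N_0$, the range is compact and $L$ is bounded away from zero near the origin; this follows from lower semicontinuity and the proof of \cite[Corollary 1.7]{Hong}. Hence the global assertions follow from the local ones.

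Let $G$ be an annulus, a finite union of balls with disjoint closures, or the exterior of such a union, and suppose $d(S(X_0),G^c)>0$. Let $X_G$ be the exit measure, which is carried by $\mR\cap\partial G$. Let $\cE_G$ be the $\sigma$-field of the paths stopped on leaving $G$, and let $I_G$ be their occupation measure. The \emph{special Markov property} (\cite{Leg95}; see also \cite[Section 2]{Hong}) states that, under $\P_{X_0}$ or $\N_{X_0}$,
\begin{equation}\label{e:smp}
I=I_G+\sum_iI(W^i),\quad\text{where, given $\cE_G$, }\sum_i\delta_{W^i}\text{ is Poisson with intensity }\N_{X_G}.
\end{equation}
We have $\N_y(X_G(1))\le1$. For bounded $G$ and continuous $g\ge0$, the function $\N_y(1-e^{-X_G(g)})$ solves $\Delta u=u^2$ in $G$ with boundary values $g$ \cite[Chapter V]{Leg99}. For bounded Lipschitz $f\ge0$, the function $u_f(y)=\N_y(1-e^{-I(f)})$ is bounded and $C^2$, and
\begin{equation}\label{e:uf}
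\Delta u_f=u_f^2-2f .
\end{equation}
This follows by letting $t\to\infty$ in the log-Laplace equation; see \cite{Isc86}.

Put $\lambda_d=2(4-d)$ and
\[V(y)=\lambda_d|y|^{-2},\qquad V^\lambda(y)=\N_y(1-e^{-\lambda L^0}),\qquad V_1^\lambda(y)=\N_y(L^0e^{-\lambda L^0}).\]
We regard radial functions also as functions of the radius. By \cite[Section 2]{MP}, $V^\lambda$ decreases in $|y|$, and $V^\lambda(y)\uparrow\N_y(L^0>0)=V(y)$ as $\lambda\uparrow\infty$. By \cite[Propositions 3.2 and 3.8]{Hong},
\begin{equation}\label{e:one}
\lambda^{1+\alpha}V_1^\lambda(y)\le C|y|^{-p},\qquad \lim_{\lambda\to\infty}\lambda^{1+\alpha}V_1^\lambda(y)=K|y|^{-p}.
\end{equation}
By \cite[Proposition 6.1]{MP}, in the form \cite[(4.12), (5.2) and (5.6)]{Hong}, for $\lambda\ge1$ and distinct $x_1,x_2\in\cK$,
\begin{equation}\label{e:two}
\lambda^{2+2\alpha}\,\E_{X_0}\big(L^{x_1}L^{x_2}e^{-\lambda(L^{x_1}+L^{x_2})}\big)\le C|x_1-x_2|^{-\beta}.
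\end{equation}
The mean measure of $\cL$ under $\P_{X_0}$ is absolutely continuous \cite[Theorem 1.10]{Hong}.

\subsection{Balls on which the local time is small}
Let $G_r^x=\{z:|z-x|>r\}$ and $m_r^x=r^{-2}X_{G_r^x}(1)$. Define the events
\[
A(x,r)=\Big\{\min_{\bar B(x,r)}L\le r^{4-d}\Big\},\qquad
\Lambda(x,r)=A(x,r)\cap\{L\not\equiv0\text{ on }\bar B(x,r)\}.
\]
Both increase with $r$. If $A(x,r)$ holds for a sum of clusters, then it holds for each summand. For admissible $\Phi$, the variable $\Phi(L^{x,r})$ vanishes off $\Lambda(x,r)$.

\begin{lemma}\label{l:cover}
Let $\mu\in M_F$ be carried by $\partial B_r$, and put $m=r^{-2}\mu(1)$. For $\eps\le r/2$,
\[\P_\mu(A(0,\eps))\le Ce^{-cm},\qquad \P_\mu(\Lambda(0,\eps))\le Cme^{-cm}.\]
\end{lemma}
\begin{proof}
By monotonicity and scaling we may take $r=2$ and $\eps=1$. Since $L$ is continuous, there is $\delta\in(0,1/2)$ with $q=\N_{e_1}(1-\exp(-\min_{\bar B_\delta}L))>0$. If $|y|=2$ and $|z|\le1$, then $1\le|y-z|\le3$, and scaling gives $\N_y(1-\exp(-\min_{\bar B(z,\delta)}L))\ge q/9$. The minimum of a sum is at least the sum of the minima. Hence
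\[\P_\mu\Big(\min_{\bar B(z,\delta)}L\le1\Big)\le e\cdot e^{-q\mu(1)/9}.\]
Covering $\bar B_1$ by finitely many such balls gives the first bound. The second follows from it for $m\ge1$, and from \eqref{e:exit} for $m\le1$.
\end{proof}

\begin{lemma}\label{l:mass}
Write $m=m_r^x$ and let $a>0$. Constants may depend on $a$.

\noindent(a) If $|y-x|>r$, then
\[\N_y(me^{-\lambda_dm})=r^\beta|y-x|^{-p},\qquad \N_y(me^{-am})\le Cr^\beta|y-x|^{-p}.\]
Moreover $\E_{X_0}(me^{-am})\le Cr^\beta$.

\noindent(b) If $|y-x|>2r$, then $\N_y(\Lambda(x,r))\le Cr^\beta|y-x|^{-p}$. Moreover
\[\P_{X_0}(\Lambda(x,r))+\P_{X_0}(0<m\le1)\le Cr^\beta.\]
(c) There is a constant $R_1\ge4$ with the following property. Let $s=|x_1-x_2|\ge R_1r$, $G=G_r^{x_1}\cap G_r^{x_2}$ and $m_i=r^{-2}X_G(\partial B(x_i,r))$. Then
\[\E_{X_0}\big((m_1+m_2)e^{-a(m_1+m_2)}\big)\le Cr^\beta,\qquad \E_{X_0}\big(m_1m_2e^{-a(m_1+m_2)}\big)\le Cr^{2\beta}s^{-\beta}.\]
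\end{lemma}
\begin{proof}
(a) Let $\lambda=\kappa r^{d-4}$, so that $\lambda^{-\alpha}=\kappa^{-\alpha}r^\beta$. By \eqref{e:smp} and scaling,
\[\lambda V_1^\lambda(y-x)=\kappa V_1^\kappa(1)\,\N_y\big(me^{-V^\kappa(1)m}\big).\]
Multiply by $\kappa^\alpha$, let $\kappa\to\infty$ and use \eqref{e:one} to get the identity. For the inequality, choose $\kappa$ so small that $V^\kappa(1)\le a/2$, and use \eqref{e:one} again. By Mecke's formula, $\E_{X_0}(me^{-am})\le\N_{X_0}(me^{-am})$.

(b) For the bounds on $\Lambda(x,r)$, condition on $\cE_{G_{2r}^x}$ and apply Lemma \ref{l:cover} and (a). On $\{0<m\le1\}$ the range meets $\partial B(x,r)$, and $L^x=0$ has conditional probability $e^{-\lambda_dm}\ge e^{-\lambda_d}$. Thus $\P_{X_0}(0<m\le1)\le C\P_{X_0}(\Lambda(x,2r))$.

(c) Keep $\lambda$ and the small $\kappa$ from (a). We have
\[\E_{X_G}(\lambda L^{x_i}e^{-\lambda L^{x_i}})\ge cm_ie^{-a(m_1+m_2)},\]
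and the mean of the left side is at most $Cr^\beta$ by \eqref{e:one}. This gives the first bound.

Choose $R_1$ so that $\N_{e_1}(L^0>0,\ \mR\subset B_{R_1})>0$, and put $\Sigma=\lambda(L^{x_1}+L^{x_2})$. Then $\N_y(\lambda L^{x_i}e^{-\Sigma})\ge cr^{-2}$ for $y\in\partial B(x_i,r)$. Keeping only pairs of distinct clusters in Mecke's formula, we get
\[
\E_{X_G}\big(\lambda^2L^{x_1}L^{x_2}e^{-\Sigma}\big)\ge e^{-\N_{X_G}(1-e^{-\Sigma})}\prod_{i=1}^2\N_{X_G}(\lambda L^{x_i}e^{-\Sigma})\ge cm_1m_2e^{-a(m_1+m_2)}.
\]
Take expectations and apply \eqref{e:two}.
\end{proof}

\section{First and second moments of local functionals}\label{s:mom}

\subsection{The one-point estimate}
\begin{proposition}\label{p:one}
Let $\Phi$ be admissible with $\|\Phi\|_\infty\le1$. Then $c(\Phi)$ exists and $|c(\Phi)|\le C$. There is a constant $R_0>2$ such that, if $R\ge R_0$, $\mu$ is carried by $\partial B_R$ and $m=R^{-2}\mu(1)$, then
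\begin{equation}\label{e:p1}
\big|\E_\mu\Phi(L^{0,1})-c(\Phi)R^{-\beta}me^{-\lambda_dm}\big|\le CR^{-2\beta}me^{-m}.
\end{equation}
If $\Phi\ge0$ and $\N_{2e_1}(\Phi(L^{0,1}))>0$, then $c(\Phi)>0$.
\end{proposition}
\begin{proof}
Define
\[h(R)=\N_{Re_1}(\Phi(L^{0,1})),\quad \ell(R)=\N_{Re_1}(\Lambda(0,1)),\quad U(R)=\N_{Re_1}(L\not\equiv0\text{ on }\bar B_1).\]
Then $|h|\le\ell\le CR^{-p}$ and $V\le U\le V+\ell$. Let $Z=\mu(1)$. Then $ZV(R)=\lambda_dm\ge2m$, and $Z\ell(R)\le CR^{-\beta}m\le m/2$ if $R_0$ is large.

The number of clusters charging $\bar B_1$ is Poisson with mean $ZU$. By rotation invariance, the event that there is exactly one contributes $Zhe^{-ZU}$ to $\E_\mu\Phi$. If there are several, then $\Phi$ vanishes unless each of them satisfies $\Lambda(0,1)$. So this case contributes at most
\[e^{-ZU}\sum_{k\ge2}\frac{(Z\ell)^k}{k!}\le(Z\ell)^2e^{Z\ell-ZV}\]
in absolute value. Also $|e^{-ZU}-e^{-ZV}|\le Z\ell e^{-ZV}$. With $b(R)=R^ph(R)$ we obtain
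\begin{equation}\label{e:p2}
\big|\E_\mu\Phi(L^{0,1})-b(R)R^{-\beta}me^{-\lambda_dm}\big|\le CR^{-2\beta}me^{-m}.
\end{equation}
Now let $R'>R$, take $\mu=X_{G_R^0}$, and integrate \eqref{e:p2} under $\N_{R'e_1}$. By \eqref{e:smp} and Lemma \ref{l:mass}(a),
\[|b(R')-b(R)|\le CR^{-\beta}.\]
So $b(R)$ converges to a limit $c(\Phi)$ at rate $R^{-\beta}$, and \eqref{e:p1} follows.

Suppose $\Phi\ge0$, and now write $m=m_2^0$. The one-cluster term gives
\[h(R)\ge4h(2)\,\N_{Re_1}(me^{-4U(2)m}).\]
By Lemma \ref{l:mass}(a), the measure $me^{-\lambda_dm}\,d\N_{Re_1}$ has mass $2^\beta R^{-p}$, and $m$ has mean at most $C$ under its normalization. Jensen's inequality gives $h(R)\ge c\,h(2)R^{-p}$.
\end{proof}

\subsection{The second moment estimate}
\begin{proposition}\label{p:two}
Let $\Psi$ be admissible with $\|\Psi\|_\infty\le1$ and $c(\Psi)=0$. If $|\varphi|\le1_\cK$ is Borel, then
\[\E_{X_0}\Big(\Big(\eps^{-\beta}\int\varphi(x)\Psi(L^{x,\eps})\,dx\Big)^2\Big)\le C\eps^{\beta/2}.\]
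\end{proposition}
\begin{proof}
Let $x_1,x_2\in\cK$, $s=|x_1-x_2|$ and $\Psi_i=\Psi(L^{x_i,\eps})$. Suppose first that $s\ge(R_0\vee R_1)^4\eps$, and put $r=\eps^{3/4}s^{1/4}$. Then $r\ge R_0\eps$ and $s\ge R_1r$. Take $G$ and $m_i$ as in Lemma \ref{l:mass}(c), and condition on $\cE_G$.

Let $\Psi_i'$ and $A_i'$ be the variable $\Psi_i$ and the event $A(x_i,\eps)$, computed using only the clusters that start on $\partial B(x_i,r)$. The pairs $(\Psi_1',A_1')$ and $(\Psi_2',A_2')$ are conditionally independent. By Proposition \ref{p:one} and scaling,
\[|\E_{X_0}(\Psi_1'\Psi_2'\mid\cE_G)|\le C(\eps/r)^{4\beta}m_1m_2e^{-m_1-m_2}.\]

Let $J$ be the event that a cluster starting on one of the two spheres meets the closed $\eps$-ball inside the other. Off $J$ we have $\Psi_1\Psi_2=\Psi_1'\Psi_2'$. Off $A_1'\cap A_2'$ both products vanish. The events $A_i'$ are preserved when a cluster is removed. So Mecke's formula, \eqref{e:exit} and Lemma \ref{l:cover} give
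\[\P_{X_0}(J\cap A_1'\cap A_2'\mid\cE_G)\le C(r/s)^2(m_1+m_2)e^{-c(m_1+m_2)}.\]
By Lemma \ref{l:mass}(c),
\begin{align*}
|\E_{X_0}(\Psi_1\Psi_2)|&\le C(\eps/r)^{4\beta}r^{2\beta}s^{-\beta}+Cr^{2+\beta}s^{-2}\\
&=C\eps^{2\beta}s^{-\beta}\big[(\eps/s)^{\beta/2}+(\eps/s)^{(6-5\beta)/4}\big]\le C\eps^{2\beta}\eps^{\beta/2}s^{-3\beta/2},
\end{align*}
where the last step uses $\beta<6/7$.

For the remaining values of $s$ we use $|\E_{X_0}(\Psi_1\Psi_2)|\le\P_{X_0}(\Lambda(x_1,\eps))\le C\eps^\beta$. Since $3\beta/2<d$, integration over $\cK^2$ gives the bound $C(\eps^{\beta/2}+\eps^{d-\beta})\le C\eps^{\beta/2}$.
\end{proof}

\section{The zero set and proof of Theorem \ref{t:zero}}\label{s:zero}

Define
\[f_{x,\eps}(z)=\frac{\eps^2}{(\eps^2+|z-x|^2)^3}.\]
The quantity $I(f_{x,\eps})$ is a smoothed form of $\eps^{-4}I(B(x,\eps))$ and is invariant under scaling.

Let $u\in C_b^2$ be nonnegative. By the martingale problem for $X$, the process
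\[\exp\Big(-X_t(u)-\int_0^tX_s\big(\tfrac12(u^2-\Delta u)\big)\,ds\Big)\]
is a positive local martingale. As $X$ dies out, Fatou's lemma yields
\begin{equation}\label{e:super}
\E_{X_0}\exp\big(-I(\tfrac12(u^2-\Delta u))\big)\le e^{-X_0(u)}.
\end{equation}
We apply this to $u(z)=a/(\eps^2+|z-x|^2)$, for which
\begin{equation}\label{e:calc}
\tfrac12(u^2-\Delta u)=4af_{x,\eps}-\frac{a(\lambda_d-a)}{2(\eps^2+|z-x|^2)^2}.
\end{equation}

\subsection{The occupation measure near a zero}
\begin{lemma}\label{l:thin}
$\P_{X_0}$-a.s., every $x\in O$ with $L^x=0$ satisfies $\liminf_{\eps\downarrow0}I(f_{x,\eps})<\infty$.
\end{lemma}
\begin{proof}
Let $g_x(t)=\int(e^{-2t}+|z-x|^2)^{-2}I(dz)$, so that $g_x'(t)=4I(f_{x,e^{-t}})$. Put
\[Q(x,t,a)=a\big[(4-d-a/2)g_x(t)-g_x'(t)\big].\]
By \eqref{e:super} and \eqref{e:calc}, $\E_{X_0}e^{Q(x,t,a)}\le1$. On $\cK\times[n,n+1]\times[0,1]$ the function $Q$ has Lipschitz constant at most $CI(1)e^{5n}$. This set has an $e^{-5n}$-net with at most $Ce^{25n}$ points, and at each of them $\P_{X_0}(Q>26n)\le e^{-26n}$. By the Borel--Cantelli lemma, almost surely, for all large $t$,
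\begin{equation}\label{e:ode}
g_x'(t)\ge(4-d-a/2)g_x(t)-27t/a\qquad\text{for all }x\in\cK\text{ and }a\in(0,1].
\end{equation}

Let $x\in\cK$ satisfy $L^x=0$. Since $d<4$, the kernels $\eps^{4-d}(\eps^2+|z|^2)^{-2}$ form a multiple of an approximate identity. Continuity of $L$ at $x$ therefore gives $g_x(t)=o(e^{(4-d)t})$.

Take $a=t^{-2}$ in \eqref{e:ode}, and put $b(t)=(4-d)t+1/(2t)$. Then $(e^{-b}g_x)'\ge-27t^3e^{-b}$ and $e^{-b}g_x\to0$. Integrating from $t$ to infinity gives $g_x(t)\le Ct^3$.

Next take $a=1$. Then $(e^{-t/2}g_x)'\ge-27te^{-t/2}$, and we now know that $e^{-t/2}g_x\to0$. The same integration gives $g_x(t)\le54t+108$ for large $t$. Hence $\liminf_{t\to\infty}g_x'(t)\le54$.
\end{proof}

\subsection{Opening a hole}
Let $b=\N_{e_1}(\mR\cap\bar B_{1/2}\ne\emptyset)<\infty$. Since $\N_{e_1}$ is infinite, we can fix $\kappa\ge4\lambda_d$ so large that $f=\kappa f_{0,1}$ satisfies
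\begin{equation}\label{e:kappa}
u_f(e_1)\ge b+1.
\end{equation}
The next lemma is a crude relative of an avoidance estimate of Abraham and Werner \cite{AW}. What matters for us is that the exponent exceeds $d$.

\begin{lemma}\label{l:far}
For $|y|=1$ and $R>0$,
\[\N_y\big(e^{-I(f)};\ \mR\cap\bar B_{1/2}\neq\emptyset,\ \mR\not\subset\bar B_R\big)\le CR^{-10/3}.\]
\end{lemma}
\begin{proof}
As $b<\infty$, we may assume $R\ge4$. Apply \eqref{e:super} and \eqref{e:calc} with $a=\lambda_d$ and $X_0=\delta_z$ to see that $u_f(z)\ge\lambda_d/(1+|z|^2)$. Hence $\psi(z)=(1+|z|^2)^{2/3}$ satisfies
\[\Delta\psi\le\frac{4d}{3}\,\frac{\psi}{1+|z|^2}\le2u_f\psi .\]
Let $\chi(z)=d(z,\bar B_R)\wedge1$ and
\[w_n(z)=u_{f+n\chi}(z)-u_f(z)=\N_z\big(e^{-I(f)}(1-e^{-nI(\chi)})\big).\]
By \eqref{e:uf}, $\Delta w_n\ge2u_fw_n$ in $B_R$. By \eqref{e:exit}, $w_n\le CR^{-2}$ on $\partial B_{R/2}$. The maximum principle gives
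\[w_n(y)\le CR^{-2}\psi(y)/\psi(R/2)\le CR^{-10/3}.\]
Let $n\to\infty$.
\end{proof}

\begin{proposition}\label{p:hole}
Let $U$ be an open ball with $\bar U\subset O$, and let $H=U\setminus\mR$. If $\bar B(x,\eps)\subset U$, then
\[
\E_{X_0}\big(e^{-\kappa I(f_{x,\eps})};\,H=\emptyset\big)\le C\,\E_{X_0}\Big(\Big(\frac{\eps}{\diam H}\Big)^{10/3};\,B(x,\eps/2)\subset H\Big),
\]
where $C$ depends only on $d$.
\end{proposition}
\begin{proof}
By translation and scaling, take $x=0$ and $\eps=1$. Let $G=G_1^0$ and $m=X_G(1)$. Write $\E'$ for conditional expectation given $\cE_G$. Split the Poisson process in \eqref{e:smp} into the clusters $\Xi_1$ that meet $\bar B_{1/2}$ and the remaining clusters $\Xi_0$. These two processes are conditionally independent, and $\Xi_1$ has total intensity $bm$. Define
\[Q_j=\exp\Big(-\sum_{W\in\Xi_j}I(W)(f)\Big),\qquad H'=U\setminus S\Big(I_G+\sum_{W\in\Xi_0}I(W)\Big),\qquad D=\diam H'.\]
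Then $e^{-I(f)}\le Q_0Q_1$ and $B_{1/2}\subset H'$.

If $H=\emptyset$, the finitely many clusters of $\Xi_1$ cover $H'$, so one of them leaves $\bar B_{D/3}$. By Mecke's formula and Lemma \ref{l:far},
\[\E'\big(Q_11(H=\emptyset)\mid\Xi_0\big)\le CmD^{-10/3}\,\E'(Q_1).\]
Adding clusters to $\Xi_0$ decreases $Q_0$ and increases $D^{-10/3}$. The Harris inequality and \eqref{e:kappa} therefore give
\begin{align*}
\E'\big(Q_0Q_11(H=\emptyset)\big)&\le Cm\,\E'(Q_0)\E'(Q_1)\E'(D^{-10/3})\\
&=Cme^{-mu_f(e_1)}\E'(D^{-10/3})\le Ce^{-bm}\E'(D^{-10/3}).
\end{align*}
The last expression equals $C\E'(D^{-10/3};\Xi_1=0)$. On $\{\Xi_1=0\}$ we have $H=H'\supset B_{1/2}$. Taking expectations finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:zero}]
Fix $U$ as above. Sum the inequality of Proposition \ref{p:hole} over $\eps=2^{-n}$, $n\ge0$, and over all $x\in\eps\mathbb Z^d$ with $\bar B(x,\eps)\subset U$. For given $H$ and $\eps$, at most $C(\diam H/\eps)^d$ of these points satisfy $B(x,\eps/2)\subset H$, and none does if $\eps>\diam H$. Since $10/3>d$, the sum over $n$ of the right-hand sides is at most $C$. Thus
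\[\E_{X_0}\Big(\sum_{n}\sum_xe^{-\kappa I(f_{x,2^{-n}})};\ U\subset\mR\Big)\le C.\]
So, almost surely on $\{U\subset\mR\}$, the minimum of $I(f_{x,2^{-n}})$ over these lattice points tends to infinity with $n$.

Let $z\in U$, let $2^{-n}\le\eps<2^{1-n}$ be small, and let $x$ be a point of $2^{-n}\mathbb Z^d$ nearest to $z$. Then $f_{x,2^{-n}}\le Cf_{z,\eps}$. Hence, almost surely on $\{U\subset\mR\}$, we have $I(f_{z,\eps})\to\infty$ as $\eps\downarrow0$ for every $z\in U$. By Lemma \ref{l:thin}, $L>0$ throughout $U$.

Letting $U$ run through the balls with rational centres and radii, we get $O\cap\operatorname{Int}(\mR)\subset\{L>0\}$. The reverse inclusion on $O$ is clear. Finally, $F=\mR\setminus\{L>0\}$ because $\{L>0\}$ is open, so $F\cap O=\pmR\cap O$.
\end{proof}

\section{Proofs of Theorems \ref{t:as} and \ref{t:univ}}\label{s:as}

Let $\varphi\ge0$ be continuous with support in $\cK$. For $s\le1$ define
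\[\Phi_s(f)=1(0<f(0)\le s^{4-d}),\qquad \cM^\eps(dx)=\eps^{-\beta}1(0<L^x\le\eps^{4-d})\,dx.\]
By scaling, $c(\Phi_s)=s^\beta c(\Phi_1)$. Apply Proposition \ref{p:two} to $\Phi_1-s^{-\beta}\Phi_s$ with $s\in[1/2,1]$. This gives
\[\|\cM^\eps(\varphi)-\cM^{s\eps}(\varphi)\|_2\le C\|\varphi\|_\infty\eps^{\beta/4}.\]
Summing over dyadic scales, we find a limit $\cM(\varphi)$ with
\begin{equation}\label{e:rate}
\|\cM^\eps(\varphi)-\cM(\varphi)\|_2\le C\|\varphi\|_\infty\eps^{\beta/4}.
\end{equation}
By the Borel--Cantelli lemma, $\cM^{\eps_n}(\varphi)\to\cM(\varphi)$ almost surely along $\eps_n=n^{-4/\beta}$. Since $\eps^\beta\cM^\eps(\varphi)$ increases with $\eps$ and $\eps_{n+1}/\eps_n\to1$, the convergence holds almost surely as $\eps\downarrow0$. A countable dense family of test functions then yields a Radon measure $\cM$ on $O$ such that $\cM^\eps\to\cM$ vaguely, almost surely.

For $u>0$ we have $ue^{-u}=\int_u^\infty(t-1)e^{-t}dt$. Therefore
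\begin{equation}\label{e:mix}
\cL^\lambda(\varphi)=\int_0^\infty(t-1)t^\alpha e^{-t}\,\cM^{(t/\lambda)^{1/(4-d)}}(\varphi)\,dt .
\end{equation}
Almost surely $\sup_{\eps>0}\cM^\eps(\varphi)<\infty$. So dominated convergence gives $\cL^\lambda\to\alpha\Gamma(1+\alpha)\cM$ vaguely, almost surely. By Theorem \ref{t:hong}, $\cM=c_1\cL$. This proves Theorem \ref{t:as}(a). It also proves (b), since monotonicity allows us to pass from the weak inequality to the strict one.

The same identity for $ue^{-u}$ can be integrated under $\N_{e_1}$. By scaling and Lemma \ref{l:mass}(b), $\lambda^\alpha\N_{e_1}(0<L^0\le t/\lambda)$ is at most $Ct^\alpha$ and tends to $c(\Phi_1)t^\alpha$. Comparing with \eqref{e:one}, we get $c(\Phi_1)=c_1K>0$.

For a general admissible $\Phi$, apply Proposition \ref{p:two} to $\Phi-c(\Phi)\Phi_1/c(\Phi_1)$ and use \eqref{e:rate}. This proves Theorem \ref{t:univ}.

It remains to prove Theorem \ref{t:as}(c). Consider the admissible functionals
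\[\Phi_{\rm out}(f)=1(f(0)=0,\ f\not\equiv0),\qquad \Phi_{\rm bd}(f)=1\big(f\text{ has a zero in }B_1,\ f\not\equiv0\big).\]
We have $\Phi_{\rm bd}\ge\Phi_{\rm out}$, and
\[\N_{2e_1}(\Phi_{\rm out}(L^{0,1}))\ge\N_{2e_1}(L^{e_1}>0)-\N_{2e_1}(L^0>0)=V(1)-V(2)>0.\]
So both constants $c(\Phi_{\rm out})$ and $c(\Phi_{\rm bd})$ are positive, by Proposition \ref{p:one}. Balls are connected, so Theorem \ref{t:zero} gives
\[\Phi_{\rm bd}(L^{x,\eps})=1(d(x,F)<\eps)=1(d(x,\pmR)<\eps)\]
whenever $\bar B(x,\eps)\subset O$. Both $\Phi_{\rm bd}(L^{x,\eps})$ and $\Phi_{\rm out}(L^{x,\eps})$ increase with $\eps$. Hence the argument following \eqref{e:rate} turns Theorem \ref{t:univ} into almost sure convergence. We obtain (c) with $c_2=c(\Phi_{\rm bd})/K$. We also obtain, for later use, the almost sure vague convergence
\begin{equation}\label{e:out}
\eps^{-\beta}\Phi_{\rm out}(L^{x,\eps})\,dx\to K^{-1}c(\Phi_{\rm out})\,\cL .
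\end{equation}
The proofs of Theorems \ref{t:as} and \ref{t:univ} are complete. \qed

\medskip
For an open set $U$ and any finite measure $I$, define
\[\sM(U)=c_2^{-1}\liminf_{\eta\downarrow0}\eta^{-\beta}\big|\{z:d(z,U\cap\partial S(I))<\eta\}\big|.\]
This quantity depends only on $I|_U$ and is homogeneous of degree $d_f$ under dilations. It increases with $U$, and it is superadditive over sets at positive distance from each other. If $U$ is a fixed ball with $\bar U\subset O$, then $\cL(\partial U)=0$ a.s., and so $\sM(U)=\cL(U)$ a.s. by Theorem \ref{t:as}(c). In particular, scaling and the special Markov property apply to $\cL(U)$.

\section{Higher moments of the boundary local time}\label{s:high}

\begin{lemma}\label{l:npoint}
Let $\mu\in M_F$. Suppose that $r_i>2\eps$ and that the balls $\bar B(x_i,2r_i)$, $1\le i\le n$, are disjoint from each other and from $S(\mu)$. Then, with a constant $C_1$ depending only on $d$,
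\[\E_\mu\prod_{i=1}^n\Phi_{\rm out}(L^{x_i,\eps})\le\prod_{i=1}^nC_1(\eps/r_i)^\beta .\]
\end{lemma}
\begin{proof}
\emph{Step 1: one ball.} Take $\eps=1$, $r>2$ and $D=B_{2r}$. Let $L_D$ be the density of $I_D$, and put
\[u(y)=\N_y(L_D\not\equiv0\text{ on }\bar B_1),\qquad v(y)=\N_y(L_D^0>0),\qquad w=u-v\ge0.\]
We claim that
\begin{equation}\label{e:ratio}
w(y)\le C_1r^{-\beta}u(y)\qquad\text{for }|y|=r.
\end{equation}
Let $G=\{2<|y|<2r\}$. By \eqref{e:smp}, $u(y)=\N_y(1-\exp(-u(2)X_G(\partial B_2)))$ on $G$, and likewise for $v$. So $u$ and $v$ solve $\Delta u=u^2$ in $G$ and vanish on $\partial D$. Also $w\le C$ on $\partial B_2$, by \eqref{e:exit}.

If $L^0>0=L_D^0$, then some cluster starting on $\partial D$ has positive local time at $0$. Hence
\[V-v\le V(2r)\,\N_y(X_D(1))\le V(2r).\]
It follows that $u(r)\ge v(r)\ge\frac34V(r)$, and that
\[\Delta w=(u+v)w\ge2(V-V(2r))w\quad\text{in }G.\]

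Let $\nu=p+1-d/2$, so that $\nu^2=(d/2-1)^2+2\lambda_d$, and let $k^2=2V(2r)$. With $\mathrm Y_\nu$ the Bessel function of the second kind, the function
\[\psi(y)=-|y|^{1-d/2}\,\mathrm Y_\nu(k|y|)\]
solves $\Delta\psi=2(V-V(2r))\psi$. On $\bar G$ we have $k|y|\le\sqrt{2\lambda_d}\le\nu$. The first positive zero of $\mathrm Y_\nu$ exceeds $\nu$ \cite[(10.21.3)]{DLMF}, so $-\mathrm Y_\nu(t)$ is comparable to $t^{-\nu}$ on $(0,\nu]$. Since $V\ge V(2r)$ in $G$, the maximum principle gives
\[w(y)\le C\psi(y)/\psi(2)\le C|y|^{-p}.\]
This proves \eqref{e:ratio}.

\emph{Step 2: iteration.} Put $s_i=1\vee C_1^{-1}(r_i/\eps)^\beta$. For a nonnegative continuous function $\ell$ on $\bar B(x_i,\eps)$, define
\[g_i(\ell)=\begin{cases}1&\text{if }\ell\equiv0,\\ s_i&\text{if }\ell\not\equiv0\text{ and }\ell(x_i)=0,\\ 0&\text{if }\ell(x_i)>0.\end{cases}\]
The product $g=\prod_ig_i$ satisfies $g(\ell+\ell')\le g(\ell)g(\ell')$. Let $D=\bigcup_iB(x_i,2r_i)$. By \eqref{e:ratio} and scaling, $\N_y(g(L_D)-1)\le0$ for $y\in\partial B(x_i,r_i)$. Hence, for every finite measure $\mu'$ carried by these inner spheres,
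\begin{equation}\label{e:gen}
\E_{\mu'}g(L_D)\le\exp\big(\N_{\mu'}(g(L_D)-1)\big)\le1 .
\end{equation}

Starting from $\mu$, stop the paths on the inner spheres. Run the resulting clusters until they leave $D$, and call this stage the first generation. Stop the clusters that start on $\partial D$ on the inner spheres again, run them until they leave $D$ to get the second generation, and continue in this way.

Only finitely many of the original clusters reach the inner spheres, and the paths of each snake excursion form a compact family. So there are only finitely many nonempty generations. On the balls $\bar B(x_i,\eps)$, $L$ is the sum of their local times $L_{(1)},L_{(2)},\dots$. By \eqref{e:smp} and \eqref{e:gen}, $\E_\mu\prod_{j\le k}g(L_{(j)})\le1$ for every $k$. Submultiplicativity and Fatou's lemma give $\E_\mu g(L)\le1$. Finally, $g(L)\ge\prod_is_i\Phi_{\rm out}(L^{x_i,\eps})$, and the lemma follows.
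\end{proof}

\begin{proposition}\label{p:mom}
There is a constant $C_2$ such that, for all $n\ge1$, all $x\in\cK$ and all small $r$,
\[\E_{X_0}\Big(\big(r^{-d_f}\cL(B(x,r))\big)^n\Big)\le r^\beta(C_2n^\theta)^n .\]
\end{proposition}
\begin{proof}
We first show that
\begin{equation}\label{e:unif}
\E_\mu\big(\cL(B_1)^n\big)\le(Cn^\theta)^n\qquad\text{whenever }S(\mu)\cap B_2=\emptyset .
\end{equation}
For $x_1,\dots,x_n\in B_1$, let $d_i=1\wedge\min_{j\ne i}|x_i-x_j|$. Apply Lemma \ref{l:npoint} with $r_i=d_i/5$ to the points with $d_i>10\eps$. For the other points use $\eps^{-\beta}\le Cd_i^{-\beta}$. By \eqref{e:out} and Fatou's lemma,
\[\E_\mu\big(\cL(B_1)^n\big)\le C^n\int_{B_1^n}\prod_id_i^{-\beta}\,dx_1\cdots dx_n .\]

Let $d_i'=\min_{j<i}|x_i-x_j|$, with $d_1'=\infty$. For $t\le1$ we have
\[\#\{i:d_i<t\}\le2\,\#\{i:d_i'<2t\}.\]
Indeed, the points with $d_i<t$ and $d_i'\ge2t$ are $2t$-separated. Each of them has a later point within distance $t$. These later points are distinct and satisfy $d_j'<t$.

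Integrate this inequality against $dt/t$ over $(0,\delta)$, where $\delta=n^{-1/d}$. The result is
\[\prod_i\Big(1\vee\frac{\delta}{d_i}\Big)\le\prod_i\Big(1\vee\frac{2\delta}{d_i'}\Big)^2 .\]
Because $2\beta<d$, we have
\[\int_{B_1}\Big(1\vee\frac{2\delta}{d_i'}\Big)^{2\beta}dx_i\le|B_1|+Cn\delta^d\le C,\]
whatever $x_1,\dots,x_{i-1}$ are. Integrating successively in $x_n,\dots,x_1$ gives $\int\prod_id_i^{-\beta}\le C^n\delta^{-n\beta}$, which proves \eqref{e:unif}.

Now let $\xi=r^{-d_f}\cL(B(x,r))$ and $m=m_{2r}^x$. Since $\cL$ is carried by $F$, $\xi$ vanishes off $\Lambda(x,r)$. By the Cauchy--Schwarz inequality, \eqref{e:unif} and Lemma \ref{l:cover},
\[\E_{X_0}(\xi^n\mid\cE_{G_{2r}^x})\le(Cn^\theta)^n\,m^{1/2}e^{-cm}.\]
By Lemma \ref{l:mass}(a) and (b), $\E_{X_0}(m^{1/2}e^{-cm})\le Cr^\beta$.
\end{proof}

\section{The exact Hausdorff measure}\label{s:haus}

For a large integer $N$, set
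\[S=N^4,\qquad r_k=S^{-2k},\qquad \eps=r_{2N}.\]
For a constant $c_0>0$, to be fixed in Lemma \ref{l:spine}, define
\[\sB(x)=\big\{\sM(B(x,r_k))<c_0\phi(r_k)\text{ for all }N\le k<2N\big\}.\]
We shall show that few $\eps$-balls meeting the boundary have a centre at which $\sB(x)$ holds.

\subsection{A spine decomposition}
Write $A=A(0,\eps)$ and $\sB=\sB(0)$. Let $\rho=R_2\eps$, where $R_2>2$ is a large constant, and let $m=m^0_\rho$. For a path $Y$, let $\tau_r$ be its hitting time of $\bar B_r$.

We use two known formulas. The first is the Palm formula for the exit measure \cite[Sections V.1--V.2]{Leg99}. Let $Y$ be a Brownian motion under $P_y$. Given $Y$, let $(t_j,W^j)$ be the atoms of a Poisson process with intensity $1(t<\tau_\rho)\,dt\,\N_{Y_t}(dW)$. Then, for measurable $\Gamma\ge0$,
\begin{equation}\label{e:palm}
\N_y\big(X_{G_\rho^0}(1)\,\Gamma(I)\big)=E_y\Big(1(\tau_\rho<\infty)\,\Gamma\Big(\sum_jI(W^j)\Big)\Big).
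\end{equation}
The second is the change of measure in \cite[Proposition 7.1]{Hong}. Under $\hat P_y$, let $Y$ be Brownian motion with drift $-pY/|Y|^2$, which reaches the origin in finite time. For every nonnegative functional $\Gamma$ of the path up to time $\tau_\rho$,
\begin{equation}\label{e:girs}
E_y\big(1(\tau_\rho<\infty)\,\Gamma\,e^{-\int_0^{\tau_\rho}V(Y_t)dt}\big)=(\rho/|y|)^p\,\hat E_y(\Gamma).
\end{equation}

The generator of $Y$ under $\hat P$ sends $|z|^a$ to $\frac12a(a-2\nu)|z|^{a-2}$, where $\nu=p+1-d/2>2$. Taking $a=-\beta$, $2$ and $2\nu$ in It\^o's formula, we get, for $r\le|z|\le R$,
\begin{equation}\label{e:ito}
\hat E_z\int_0^{\tau_r}|Y_t|^{-p}dt\le Cr^{-\beta},\qquad \hat E_z\tau_r\le|z|^2,\qquad \hat P_z(\sup|Y|\ge R)\le(|z|/R)^{2\nu}.
\end{equation}

We enlarge $\hat P_y$ by grafting clusters onto the \emph{spine} $Y$ according to a Poisson process with intensity $1(t<\tau_\rho)\,dt\,\N_{Y_t}(dW;A)$. Under $\hat P_y$, $I$ denotes the sum of their occupation measures.

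\begin{lemma}\label{l:spine}
There is $c_0>0$ such that $\hat P_y(\sB)\le C/N$ for all large $N$ and all $|y|\ge Sr_N$.
\end{lemma}
\begin{proof}
Let $T_k=\{r_k/2<|z|<3r_k/4\}$. The $k$th \emph{segment} is the time interval $[\tau_{Sr_k},\tau_{r_k/S})$. For $N\le k<2N$ the segments are disjoint and lie in $[0,\tau_\rho]$. Let $E_k$ be the event that the sum of the clusters grafted in the $k$th segment satisfies $\sM(T_k)\ge c_0\phi(r_k)$. Let $J_k$ be the event that a cluster grafted outside this segment meets $\bar T_k$. Then
\[\sB\subset\bigcap_kE_k^c\ \cup\ \bigcup_kJ_k .\]

\emph{Step 1: the events $J_k$.} A grafted cluster that meets $\bar T_k$ satisfies $\Lambda(0,r_k)$. By Lemma \ref{l:mass}(b) and \eqref{e:exit}, such clusters are grafted at rate at most $Cr_k^\beta|Y_t|^{-p}$ while $|Y_t|\ge r_k$. They are grafted at rate at most $Cr_k^{-2}$ while $|Y_t|\le r_k/3$. Apply \eqref{e:ito} before and after the segment, setting aside the event that $Y$ later returns to radius $r_k/3$. This gives
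\[\hat P_y(J_k)\le CS^{-\beta}+(3/S)^{2\nu}+CS^{-2}\le CN^{-2}.\]
It now suffices to show that, conditionally on everything before the $k$th segment, $E_k$ has probability at least $N^{-1/2}$. For then $\hat P_y(\bigcap_kE_k^c)\le(1-N^{-1/2})^N$.

\emph{Step 2: the two ends of a segment.} Rescale so that $r_k=1$, and write $T=T_k$. By the rate bounds above, \eqref{e:ito} and Jensen's inequality, with probability at least $c$ no cluster grafted in $[\tau_S,\tau_1]$ meets $\bar T$.

Next, start the spine from any point of $\bar B_{1/4}$. By \eqref{e:ito} and Markov's inequality, with probability at least $c$ it stays in $B_{1/3}$ and reaches $\bar B_{1/S}$ within time $C$. So with probability at least $c$, no cluster grafted in this final part meets $\bar T$.

\emph{Step 3: the middle of a segment.} Let $\mathbf 1=(1,\dots,1)$. By \eqref{e:mean} we can fix $R\ge30$ such that
\[q=\N_0\big(\sM(B(5\cdot\mathbf 1,1/2))\ge1/R,\ \mR\subset B_{R/3}\big)>0 .\]
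Let $\eta$ be small, and consider the lattice $Y_{\tau_1}+R\eta\mathbb Z^d$. Call a lattice point $z$ \emph{marked} if $0.6\le|z|\le0.65$. There are at least $c\eta^{-d}$ marked points. To each we attach the \emph{target} $B(z+5\eta\mathbf 1,\eta)\subset T$. Every target is at distance at least $4\eta$ from all edges of the lattice.

Choose a nearest-neighbour lattice path in $\{1/6\le|z|\le2\}$, with at most $C\eta^{-d}$ steps, that starts at $Y_{\tau_1}$, visits every marked point and ends in $\bar B_{1/5}$. Run along it at constant speed, taking time $\eta^2$ for each edge and pausing for time $\eta^2$ at each vertex.

With probability at least $\exp(-C\eta^{-d})$, the spine stays within $\eta/2$ of this trajectory. Indeed, its drift is bounded in this region. So if it starts an edge or a pause within $\eta/4$ of the trajectory, then with probability at least $c$ it stays within $\eta/2$ and finishes within $\eta/4$. The Markov property gives the claim.

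Condition on such a spine. By \eqref{e:exit}, the clusters grafted during this period that meet some target have total intensity at most $C\eta^{-d}$. Call a cluster \emph{good for $z$} if it is grafted during the first pause at the marked point $z$, at a position $y'$, and satisfies
\[\sM\big(B(y'+5\eta\mathbf 1,\eta/2)\big)\ge\eta^{d_f}/R,\qquad \mR\subset B(y',R\eta/3).\]
Such a cluster meets the target of $z$ and no other target. It also misses $B_{1/2}$, so it satisfies $A$. By scaling, the clusters that are good for $z$ have intensity $q$. Therefore, with conditional probability at least $\exp(-C\eta^{-d})$, every marked point has exactly one good cluster, and no other cluster from this period meets a target.

\emph{Step 4: conclusion.} Suppose that the events of Steps 2 and 3 all occur. Then each target is charged only by its own good cluster. By locality and superadditivity,
\[\sM(T)\ge c\eta^{-d}\eta^{d_f}=c\eta^{-\beta}.\]
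By the strong Markov property, this happens with probability at least $c\exp(-C\eta^{-d})$. Take $\eta^{-d}=(4C)^{-1}\log N$. For large $N$ the probability is at least $N^{-1/2}$, and in the original units $\sM(T_k)\ge c\,r_k^{d_f}(\log N)^\theta$. Since $\log\log(1/r_k)\le2\log N$, this implies $E_k$ when $c_0$ is small enough.
\end{proof}

\begin{proposition}\label{p:bad}
For $x\in\cK$ and large $N$, we have $\P_{X_0}(\Lambda(x,\eps)\cap\sB(x))\le C\eps^\beta N^{-1/4}$.
\end{proposition}
\begin{proof}
By translation take $x=0$. For $|z|\ge\rho$, Lemma \ref{l:mass}(b) gives
\[v(z):=\N_z(A^c)\ge V(z)-\N_z(\Lambda(0,\eps))\ge V(z)-C\eps^\beta|z|^{-p}.\]
By \eqref{e:ito} and Khas'minskii's lemma, we may fix $R_2$ so large that
\[\hat E_y\exp\Big(2\int_0^{\tau_\rho}(V-v)^+(Y_t)\,dt\Big)\le2 .\]
On the event $A$, every cluster in \eqref{e:palm} satisfies $A$. Thus \eqref{e:palm}, \eqref{e:girs}, the Cauchy--Schwarz inequality and Lemma \ref{l:spine} give, for $y\in S(X_0)$,
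\[
\N_y(m;A\cap\sB)\le\rho^\beta|y|^{-p}\,\hat E_y\big(e^{\int_0^{\tau_\rho}(V-v)(Y_t)dt};\,\sB\big)\le C\eps^\beta N^{-1/2}.
\]

Under $\P_{X_0}$, write $m$ as a sum over clusters and apply Mecke's formula. Suppose that $A\cap\sB$ holds. Then either the distinguished cluster satisfies $A\cap\sB$ by itself, or it satisfies $A$ and another cluster satisfies $\Lambda(0,r_N)$. By Lemmas \ref{l:cover} and \ref{l:mass}, $\N_{X_0}(m;A)\le C\eps^\beta$. Hence
\[\E_{X_0}(m;A\cap\sB)\le\N_{X_0}(m;A\cap\sB)+\N_{X_0}(m;A)\,\N_{X_0}(\Lambda(0,r_N))\le C\eps^\beta N^{-1/2}.\]
For $\delta\le1$, the same two lemmas give
\[\P_{X_0}(\Lambda(0,\eps),\,m\le\delta)\le C\E_{X_0}(m;m\le\delta)\le C\delta\eps^\beta .\]
So the probability in the statement is at most $C\eps^\beta(\delta+\delta^{-1}N^{-1/2})$. Take $\delta=N^{-1/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:haus}}
Let $\cH=\cH^\phi(\,\cdot\cap\pmR)$ and
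\[\bar D(z)=\limsup_{r\downarrow0}\frac{\cL(B(z,r))}{\phi(r)}.\]
The density theorems of Rogers and Taylor \cite{RT} state the following for Borel sets $E\subset\cK$ and $a>0$. If $\bar D\le a$ on $E$, then $\cL(E)\le Ca\,\cH^\phi(E)$. If $\bar D\ge a$ on $E$, then $\cH^\phi(E)\le Ca^{-1}\cL(E)$.

\medskip\noindent\emph{Step 1: $\cL\le C\cH$ on $\cK$.} Let $r=2^{-j}$, $n=\lceil\log j\rceil$ and $t=e^2C_2(n+1)^\theta$. For $\xi_x=r^{-d_f}\cL(B(x,r))$, Proposition \ref{p:mom} gives
\[\E_{X_0}(\xi_x;\xi_x>t)\le t^{-n}\E_{X_0}(\xi_x^{n+1})\le Cr^\beta(\log j)^\theta j^{-2}.\]
Cover $\cK$ by $Cr^{-d}$ balls $B(x,r/2)$ with centres in $\cK$. Then
\[\E_{X_0}\,\cL\big(\{z\in\cK:\cL(B(z,r/2))>tr^{d_f}\}\big)\le C(\log j)^\theta j^{-2}.\]
This is summable in $j$, and $tr^{d_f}\le C\phi(r)$. So almost surely $\bar D\le C$ at $\cL$-almost every point of $\cK$, and the first density theorem applies.

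\medskip\noindent\emph{Step 2: $\cH\le C\cL$ on $\cK$.} Let $E=\{z\in\cK\cap\pmR:\bar D(z)<c_0/8\}$. Given $z\in E$ and $N$, let $x$ be a point of $d^{-1}\eps\mathbb Z^d$ nearest to $z$. Then $z\in B(x,\eps)$, so $\Lambda(x,\eps)$ holds. Also $B(x,r_k)\subset B(z,2r_k)$ and $\phi(2r_k)\le8\phi(r_k)$, so $\sB(x)$ holds for all large $N$.

Let $n_N$ be the number of these lattice points within $\eps$ of $\cK$ at which both events hold. Proposition \ref{p:bad}, applied to a slightly larger compact set, gives
\[\E_{X_0}\big(n_N\,\phi(2\eps)\big)\le CN^{-1/4}(\log N)^\theta .\]
This is summable along $N=2^j$. Every point of $E$ lies in one of the counted balls for all large $j$. Hence $\cH^\phi(E)=0$ almost surely. The second density theorem, applied to $(\cK\cap\pmR)\setminus E$, completes the step.

\medskip\noindent\emph{Step 3: proportionality.} Define the Borel functional
\[\Phi(f)=\cH^\phi\big(\bar B_{1/2}\cap\partial\{f>0\}\big).\]
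Each truncation $\Phi\wedge n$ is admissible. Since $\phi$ is regularly varying, $\cH^\phi$ is homogeneous of degree $d_f$ under dilations. So Theorem \ref{t:zero} gives
\[\eps^{-\beta}\Phi(L^{x,\eps})=\eps^{-d}\cH(\bar B(x,\eps/2)).\]
For continuous $\varphi$ supported in $\cK$, it follows that almost surely
\[\eps^{-\beta}\int\varphi(x)\Phi(L^{x,\eps})\,dx\to|B_{1/2}|\,\cH(\varphi)\qquad\text{as }\eps\downarrow0.\]
By Step 2 and Proposition \ref{p:mom},
\[\E_{X_0}\big((\Phi(L^{x,\eps})-n)^+\big)\le n^{-1}\E_{X_0}\big(\Phi(L^{x,\eps})^2\big)\le Cn^{-1}\eps^\beta .\]
Apply Theorem \ref{t:univ} to $\Phi\wedge n$ and let $\eps\downarrow0$. By Fatou's lemma,
\[\E_{X_0}\Big|\,|B_{1/2}|\,\cH(\varphi)-K^{-1}c(\Phi\wedge n)\,\cL(\varphi)\Big|\le C\|\varphi\|_\infty/n .\]
The numbers $c(\Phi\wedge n)$ increase with $n$ and depend only on $n$ and $d$. By Steps 1 and 2, applied with $X_0=\delta_0$, their limit is positive and finite. Thus $\cH(\varphi)=c_3\cL(\varphi)$ almost surely, where
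\[c_3=\frac{\lim_nc(\Phi\wedge n)}{K|B_{1/2}|}.\]
Taking a countable dense family of test functions $\varphi$ gives $\cH=c_3\cL$ on $O$. \qed

\end{document}
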